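# The inhomogeneous Khintchine–Schmidt theorem for self-similar measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the inhomogeneous Khintchine dichotomy for every self-similar measure on $\mathbb R^d$ not supported in a hyperplane and for every shift, including Liouville shifts. In the divergent case we count solutions with a power-saving error. The proof rests on an effective equidistribution theorem for expanding self-similar measures in the space of affine lattices.

## 1. Introduction

Let $\varphi_1,\dots,\varphi_r$ be contracting similarities of $\mathbb R^d$, and let $\sigma$ be a probability measure with $\sigma=\sum_i\pi_i(\varphi_i)_*\sigma$, where $\pi_i>0$. We assume that $K=\operatorname{supp}\sigma$ lies in no affine hyperplane. No separation condition is imposed.

For $\gamma\in\mathbb R^d$ and non-increasing $\psi:\mathbb N\to[0,\infty)$, put
$$\mathcal N(s,T)=\#\{(p,q)\in\mathbb Z^d\times\mathbb N:\ q\le T,\ |qs-p-\gamma|_\infty<\psi(q)\},\qquad \Psi(T)=\sum_{q\le T}(2\psi(q))^d .$$

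### Previous results

For Lebesgue measure, Szüsz [Sz] and Schmidt [Sc] proved, for every $\gamma$, that $\mathcal N(s,\infty)$ is almost surely finite or infinite according as $\Psi(\infty)$ is. Schmidt also gave an asymptotic formula.

The problem for fractals goes back to Mahler [M] and Kleinbock–Lindenstrauss–Weiss [KLW]. For $\gamma=0$, after work of Khalil–Luethi [KL], it was solved by Bénard, He and Zhang [BHZ1, BHZ2], who also proved $\mathcal N\sim\Psi$. The recent extensions to weights [AG] and to nonlinear images [Sh] also concern $\gamma=0$.

For arbitrary $\gamma$, the best results I know are those of Chow and Yu [CY]. They prove the convergence case when the Fourier $\ell^1$-dimension of $\sigma$ exceeds $d-\frac d{d+1}$, and the divergence case when it exceeds $d-\frac{d-1}{d+1}$. The first condition fails for the middle-third Cantor measure. The second cannot hold when $d=1$.

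### New results

**Theorem A.** Let $\gamma\in\mathbb R^d$ be arbitrary. If $\Psi(\infty)<\infty$, then $\mathcal N(s,\infty)<\infty$ for $\sigma$-a.e. $s$. If $\Psi(\infty)=\infty$, then for $\sigma$-a.e. $s$, as $T\to\infty$,
$$\mathcal N(s,T)=\Psi(T)+O\big(\Psi(T)^{\frac d{d+1}}\log^{2d+1}\Psi(T)\big).$$
There is $c=c(\sigma)>0$ such that the error is $O(\Psi^{1/2}\log^{5/2}\Psi)$ if $\psi(q)^d\le q^{-1+c}$ for large $q$.

Even for $\gamma=0$, the error term improves on [BHZ2, Theorem 1.1].

To state the dynamical results, let $V=\mathbb R^{d+1}$ and $G=\mathrm{SL}_{d+1}(\mathbb R)$, with Lie algebra $\mathfrak g$ of dimension $k=d^2+2d$. Let $X$ be the space of unimodular lattices $\Lambda\subset V$, and $Y$ the space of grids $y=\Lambda+v$. Their Haar probability measures are $m_X$ and $m_Y$. For such a grid and $b\in\mathbb N$, write
$$\Lambda(y)=\Lambda,\quad by=\Lambda+bv,\quad |y|=\operatorname{dist}(0,y),\quad \lambda(y)=\min\big(1,\min_{0\ne w\in\Lambda}|w|\big).$$
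The grids of exact order $b$ form one $G$-orbit $Y_b$, with invariant probability measure $m_b$. It is a congruence cover of $X$ of degree at most $b^{d+1}$.

A right-invariant Riemannian metric on $G\ltimes V$ induces a metric on $Y$. Put $\|f\|=\|f\|_\infty+\operatorname{Lip}f$ and
$$a_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad u(s)=\begin{pmatrix}I_d&s\\0&1\end{pmatrix},\qquad \nu_{t,y}(f)=\int f(a_tu(s)y)\,d\sigma(s).$$

**Theorem B.** For every $\varepsilon\in(0,1)$ there is $c>0$ with the following property. Let $t\ge0$ and $Q\ge1$. If $\lambda(y)\ge e^{-ct}$ and $|by|\ge e^{-(1-\varepsilon)t/(d+1)}$ for all $1\le b\le Q$, then
$$|\nu_{t,y}(f)-m_Y(f)|\ll_\varepsilon (Q^{-c}+e^{-ct})\|f\|.$$

For Lebesgue measure, results of this kind are due to Strömbergsson [St] and Kim [K].

The next theorem has no Diophantine hypothesis. Let $y_\gamma=\mathbb Z^{d+1}-(\gamma,0)$.

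**Theorem C.** For every $\varepsilon\in(0,1)$ there is $c>0$ such that, uniformly in $\gamma\in\mathbb R^d$, $t\ge0$ and Lipschitz $h:K\to\mathbb R$,
$$\int h(s)f(a_tu(s)y_\gamma)\,d\sigma=\sigma(h)\int_{[0,1]^d}f(a_tu(s)y_\gamma)\,ds+O_\varepsilon\Big(\|f\|\big(e^{-ct}\|h\|_\infty+e^{-(1-\varepsilon)t}\operatorname{Lip}h\big)\Big).$$

### Method and credit

The starting point is an idea from Boyer's work on limit theorems for random walks on tori [B]. He sums drift functions over all finite orbits. This shows that a Diophantine condition on the starting point persists along the walk, so that equidistribution estimates can be restarted at later times. We do the same with the orbits $Y_b$ (Lemma 2).

We then follow the scheme of Bénard–He [BH1] and [BHZ1], which has roots in [BFLM]: positive dimension, then full dimension, then spectral gap. The new obstacle is that a measure on $Y$ could look like a graph over $X$. To exclude this, we measure dimension at independent scales in the base and the fibre, and prove by a maximum principle that the resulting function is linear.

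Submodularity for generic sums and intersections, used in Lemma 3, appears in [H, BH2, L]. Our iteration of it resembles Arıkan's polarization [A]. In §6 we compare moments with those for Lebesgue measure, as in [CY], and truncate in the spirit of [Sc].

Three substantial results are used without proof: equidistribution on $X$ [BHZ2], the discretized projection theorem [H], and decay of matrix coefficients. Each is stated where it is needed.

Constants may depend on the similarities, their weights, and parameters that have been fixed. The letters $c,A$ denote positive constants that may change. The mass of a measure $\xi$ is $|\xi|$.

## 2. The walk and its drift function

A random point $s$ of law $\sigma$ is coded by independent letters. For a word $w$ write
$$\varphi_w(s)=\varphi_{w_1}\circ\dots\circ\varphi_{w_n}(s)=e^{-\tau_w}O_ws+s_w,\qquad o_w=\operatorname{diag}(O_w,1),\qquad g_w=o_w^{-1}a_{\tau_w}u(s_w).$$
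If $w$ is the prefix of the coding up to a stopping time, then $s=\varphi_w(s')$, where $s'$ has law $\sigma$ and is independent of $w$. Moreover,
$$a_tu(s)=o_w\,a_{t-\tau_w}u(s')\,g_w. \tag{2.1}$$
In particular, $g_w$ differs from $a_{\tau_w}u(s)$ by a bounded left factor. Matrices of determinant $-1$ also act on $Y$, preserving $m_Y$ and each $m_b$.

We use two stopping rules.

- The word $w(t)$ is the shortest prefix with $\tau_w\ge t$. Thus $\tau_{w(t)}=t+O(1)$.
- Cut the coding each time the prefix preserves orientation. The pieces are i.i.d., and their lengths have exponential tails. If $w$ consists of the first $n$ pieces, put $y_n=g_wy$ and $\tau_n=\tau_w$.

Then $(y_n)$ is a random walk with i.i.d. steps in $G$. With $\ell=\mathbb E\tau_1$, we have
$$\mathbb P(|\tau_n-\ell n|>\varepsilon n)\ll e^{-c(\varepsilon)n}. \tag{2.2}$$

Let $x\in X$. Let $x_t$ denote either $a_tu(s)x$ or the walk from $x$ at integer time $t$. Theorems 1.2 and 1.3 of [BHZ2] state that, for some $l=l(d)$ and all smooth $f$ on $X$,
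$$|\mathbb Ef(x_t)-m_X(f)|\ll\|f\|_{C^l}\operatorname{inj}(x)^{-1}e^{-ct}.$$
The injectivity radius satisfies $\operatorname{inj}(x)\gg\lambda(x)^{d+1}$. For a Borel set $E\subset X$ and $0<\rho\le1/4$, let $E^\rho=\{hx':x'\in E,\ |h-1|\le\rho\}$. Smoothing gives
$$\mathbb P(x_t\in E)\le m_X(E^\rho)+O\big((\rho\lambda(x))^{-A}e^{-ct}\big). \tag{2.3}$$
Thickening by a constant and using $m_X(\lambda<\rho)\ll\rho$, we also get
$$\mathbb P(\lambda(x_t)<\rho)\ll\rho+\lambda(x)^{-A}e^{-ct}. \tag{2.4}$$

The following fact is known [BHZ2, §4]. We include a short proof.

**Lemma 1.** For polynomials $P$ on $(\mathbb R^d)^n$ of bounded degree and norm one, $\sigma^{\otimes n}(|P|\le\rho)\ll\rho^c$. The constants depend on $n$ and the degree.

*Proof.* By Fubini and induction, we may take $n=1$.

Suppose a nonzero polynomial $P$ vanishes on $K$, and take it of minimal degree. Let $z$ be the fixed point of some $\varphi_w$. Expand $P$ about $z$ in the identity $P(\varphi_w^is)=0$, $s\in K$, and let $i\to\infty$ with $O_w^i\to1$. The lowest nonzero homogeneous part of $P$ then vanishes on $K$. By minimality, $P$ is homogeneous about $z$, so $(s-z)\cdot\nabla P=(\deg P)P$. Such points $z$ are dense in $K$, so their differences span $\mathbb R^d$. Hence $\nabla P=0$, a contradiction.

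By compactness there is $n_0$ such that each $P$ of norm one satisfies $|P|\gg1$ on $\varphi_w(K)$ for some word $w$ of length $n_0$. Also $\|P\circ\varphi_w\|\ge e^{-A|w|}\|P\|$ for all $w$. Applying this to $i$ successive blocks of $n_0$ letters gives $\sigma(|P|<ce^{-An_0i})\le(1-c)^i$. ∎

Define the height
$$H_Q(y)=\max\big(\lambda(y)^{-1},\ \max_{b\le Q}|by|^{-1}\big).$$
It changes by a bounded factor under a bounded element of $G$.

**Lemma 2.** There is $A_1$ such that for every $\varepsilon\in(0,1)$ there is $c>0$ with the following property. If $\lambda(y)\ge e^{-ct}$ and $|by|\ge e^{-(1-\varepsilon)t/(d+1)}$ for all $b\le Q$, then
$$\sigma\{s:H_Q(a_tu(s)y)>Q^{A_1}\}\ll_\varepsilon Q^{-1}.$$

*Proof.* Fix a small $\vartheta>0$. Following Boyer, put
$$U(z)=\sum_{b\le Q}b^{-2}|bz|^{-\vartheta}.$$
For $v=(v',v_{d+1})\in V$ we have $|a_Tu(s)v|\ge e^{T/(d+1)}|v'+v_{d+1}s|$. So Lemma 1 gives
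$$\int|a_Tu(s)v|^{-\vartheta}d\sigma\ll e^{-\vartheta T/(d+1)}|v|^{-\vartheta}.$$
All points of $bz$, except possibly a shortest one, have length at least $\lambda(z)/2$. Since $z\mapsto bz$ commutes with the linear action,
$$\nu_{T,z}(U)\ll e^{-\vartheta T/(d+1)}U(z)+e^{\vartheta T}\lambda(z)^{-\vartheta},$$
uniformly in $Q$, $T$ and $z$. Apply (2.1) with $w=w(t)$ and fix $T=T(\varepsilon)$ large. This yields
$$\nu_{t+T,y}(U)\le e^{-\vartheta(1-\varepsilon)T/(d+1)}\nu_{t,y}(U)+O_\varepsilon\big(\nu_{t,y}(\lambda^{-\vartheta})\big).$$
By (2.4) and the bound $\lambda(a_tu(s)y)\gg e^{-t}\lambda(y)$, we have $\nu_{t,y}(\lambda^{-\vartheta})\ll1+\lambda(y)^{-A}e^{-ct}$ for small $\vartheta$. Iterating,
$$\nu_{t,y}(U+\lambda^{-\vartheta})\ll_\varepsilon e^{-\vartheta(1-\varepsilon)t/(d+1)}U(y)+1+\lambda(y)^{-A}e^{-c(\varepsilon)t}.$$
Under the hypotheses the right side is $O_\varepsilon(1)$. As $H_Q^\vartheta\le Q^2U+\lambda^{-\vartheta}$, Markov's inequality gives the result with $A_1=3/\vartheta$. ∎

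## 3. Two Euclidean lemmas

Let $(S_s)_{s\in K}$ be symmetric convex bodies in a Euclidean space. A finite measure $\xi$ is *$(\mu,\eta)$-thin along $(S_s)$* if there are measures $\xi_s\le\xi$, measurable in $s$, with
$$\int|\xi-\xi_s|\,d\sigma(s)\le\eta|\xi|,\qquad \xi_s(z+S_s)\le\mu\quad\text{for all }s,z.$$
Dilating the bodies by a constant changes $\mu$ by a constant factor.

Let $\delta>0$ be small. A *flag* is a triple of subspaces $F=(F^1,F^2,F^3)$ with $F^1\subset F^2\subset\mathfrak g$ and $F^3\subset V$. Let $T(F)$ be the set of $(Z,v)\in\mathfrak g\oplus V$ with
$$|Z|\le\delta^{-1},\quad \operatorname{dist}(Z,F^1)\le1,\quad \operatorname{dist}(Z,F^2)\le\delta,\qquad |v|\le\delta^{-\frac d{d+1}},\quad \operatorname{dist}(v,F^3)\le\delta^{\frac1{d+1}}.$$
For the line $L_s=\mathbb R(-s,1)$, put
$$F(s)=\big(\{Z:ZV\subset L_s,\ ZL_s=0\},\ \{Z:ZL_s\subset L_s\},\ L_s\big),\qquad T_s=T(F(s)).$$
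For $s\in K$ and $e^{-t}=\delta$, the body $T_s$ is comparable, up to constant dilation, with
$$\{(Z,v):|\operatorname{Ad}(a_tu(s))Z|\le1,\ |a_tu(s)v|\le1\}. \tag{3.1}$$
Finally, put
$$U_j=\{(Z,v):|Z|\le\delta^{j_1},\ |v|\le\delta^{j_2}\}\quad(j\in\mathbb R^2),\qquad J=\{-1,0,1\}\times\{-\tfrac d{d+1},\tfrac1{d+1}\}.$$

**Lemma 3.** There is a probability measure $\pi$ on $J$, with mean zero and $\pi(j_1=0)>0$, that has the following property. Given reals $(\beta_j)_{j\in J}$ and $\varepsilon>0$, there is $\eta>0$ such that, for small $\delta$, every measure $\xi$ on $\mathfrak g\oplus V$ with
$$|\xi|\le1,\qquad \xi(z+U_j)\le\delta^{\beta_j}\quad\text{for all }z\text{ and }j\in J$$
is $(\delta^{\bar\beta-\varepsilon},\delta^\eta)$-thin along $(T_s)$, where $\bar\beta=\sum_j\pi(j)\beta_j$.

*Proof.* **Step 1: construction of $\pi$.** Let $\wedge$ and $\vee$ denote componentwise intersection and sum of flags. For $\omega\in\{\wedge,\vee\}^l$, define a flag $F_\omega$, depending rationally on $2^l$ points of $\mathbb R^d$, by $F_\emptyset=F$ and
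$$F_{\omega\wedge}(\mathbf s,\mathbf s')=F_\omega(\mathbf s)\wedge F_\omega(\mathbf s'),\qquad F_{\omega\vee}(\mathbf s,\mathbf s')=F_\omega(\mathbf s)\vee F_\omega(\mathbf s').$$
Choose the letters of $\omega$ by fair coin tosses. The generic dimension of each component is a bounded integer martingale. At each step its two possible increments are opposite. So almost surely there is a step at which both are zero.

At that step the component takes the same value at two independent generic parameters, so it is constant. Now $F(s)$ is a $G$-equivariant function of $L_s$, and the lines $L_s$ fill a Zariski open subset of projective space. Hence the constant subspace is $G$-invariant. As $\mathfrak g$ and $V$ are irreducible, it is zero or the whole space, and it remains so afterwards.

Thus almost surely $T(F_\omega)$ is eventually equal to some $U_j$ with $j\in J$. Let $\pi$ be the law of $j$. The initial dimensions are $d$, $k-d$ and $1$. By the martingale property,
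$$\pi(j_1=-1)=\pi(j_1=1)=\tfrac dk,\qquad \pi\big(j_2=-\tfrac d{d+1}\big)=\tfrac1{d+1}.$$
So $\pi$ has mean zero, and $\pi(j_1=0)=d^2/k>0$.

**Step 2: submodularity.** Let $z$ have law $\xi/|\xi|$, and put
$$I(F)=\frac{\log\xi(z+T(F))}{\log\delta}\ge0.$$
Fix $\omega$ and $\varepsilon'>0$. Let $F=F_\omega(\mathbf s)$ and $F'=F_\omega(\mathbf s')$, where all parameters have law $\sigma$ and are independent of each other and of $z$. We claim that, outside probability $O(\delta^c)$,
$$I(F)+I(F')\ge I(F\wedge F')+I(F\vee F')-O(\varepsilon'). \tag{3.2}$$

Any two chains of subspaces have a common adapted basis. Choose one for $F,F'$ over the field of rational functions in $(\mathbf s,\mathbf s')$. By Lemma 1, outside probability $O(\delta^c)$, its specialization is an adapted basis whose matrix and inverse have norms at most $\delta^{-\varepsilon'}$.

The four bodies in (3.2) are then comparable, up to $\delta^{-O(\varepsilon')}$, with coordinate boxes in this basis. Round their sides to powers of two. We obtain tilings $\mathcal P,\mathcal P',\mathcal P^\wedge,\mathcal P^\vee$, where $\mathcal P^\wedge$ is the common refinement of the first two and $\mathcal P^\vee$ is a common coarsening. Writing $\mathcal P(z)$ for the tile containing $z$, we have
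$$\int\frac{\xi(\mathcal P(z))\,\xi(\mathcal P'(z))}{\xi(\mathcal P^\wedge(z))\,\xi(\mathcal P^\vee(z))}\,d\xi(z)\le\sum_{R\in\mathcal P^\vee}\ \sum_{P,P'\subset R}\frac{\xi(P)\xi(P')}{\xi(R)}=|\xi|.$$

For each of the four tilings and its body $T$, both the ratio $\xi(z+T)/\xi(\mathcal P(z))$ and its reciprocal have $\xi$-integral at most $\delta^{-O(\varepsilon')}|\xi|$. For the ratio, use that the sets $P+T$ overlap at most $\delta^{-O(\varepsilon')}$ times. For the reciprocal, cut each tile into $\delta^{-O(\varepsilon')}$ pieces whose difference sets lie in $T$. Markov's inequality now gives (3.2).

**Step 3: iteration.** Take independent $s_1,\dots,s_{2^l}$ of law $\sigma$. At each level $i<l$, apply (3.2) to every word of length $i$ and to the two halves of every dyadic block of $2^{i+1}$ parameters. Summing, outside probability $O(\delta^c)$ we have
$$2^{-l}\sum_iI(F(s_i))\ge2^{-l}\sum_{|\omega|=l}I(F_\omega)-O(l\varepsilon')\ge\bar\beta-\varepsilon/2.$$
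The last inequality holds by Step 1 if we first take $l$ large and then $\varepsilon'$ small.

Let $q(z)=\sigma\{s:I(F(s))<\bar\beta-\varepsilon/2\}$. By independence, $\mathbb E\,q^{2^l}\ll\delta^c$, so $\mathbb E\,q\ll\delta^{c/2^l}$. Let $\xi_s$ be the restriction of $\xi$ to the points where $I(F(s))\ge\bar\beta-\varepsilon/2$. It gives each translate of $T_s/2$ mass at most $\delta^{\bar\beta-\varepsilon/2}$, which proves the lemma. ∎

We next use Bourgain's projection theorem, in the higher-rank form due to He [H, Theorem 1]. We state it for hyperplanes, writing $N_\delta$ for the covering number.

> Given $0<\alpha<d+1$ and $\kappa>0$, there is $\varepsilon_1>0$ such that the following holds for small $\delta$. Let $E$ be a subset of the unit ball of $V$, and let $\mathbf n$ be a random unit vector. Suppose that, for all $\rho\ge\delta$, all $z$ and all unit vectors $v$,
> $$N_\delta(E)\ge\delta^{-\alpha+\varepsilon_1},\quad N_\delta(E\cap B(z,\rho))\le\delta^{-\varepsilon_1}\rho^\kappa N_\delta(E),\quad \mathbb P(|\langle\mathbf n,v\rangle|\le\rho)\le\delta^{-\varepsilon_1}\rho^\kappa.$$
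> Then, with probability at least $1-\delta^{\varepsilon_1}$, every $E'\subset E$ with $N_\delta(E')\ge\delta^{\varepsilon_1}N_\delta(E)$ satisfies $N_\delta(\operatorname{proj}_{\mathbf n^\perp}E')\ge\delta^{-\alpha d/(d+1)-\varepsilon_1}$.

Let $\Theta_s=\{v\in V:|v|\le1,\ \operatorname{dist}(v,L_s)\le\delta\}$.

**Lemma 4.** For $0<\alpha<d+1$ there is $\varepsilon_0>0$ such that the following holds for small $\delta$. If a finite measure $\xi$ on $V$ satisfies $\xi(B(z,\rho))\le\rho^\alpha$ for all $z$ and $\delta\le\rho\le1$, then $\xi$ is $(\delta^{\alpha d/(d+1)+\varepsilon_0},\delta^{\varepsilon_0})$-thin along $(\Theta_s)$.

*Proof.* Cut $V$ into cubes of diameter one. A translate of $\Theta_s$ meets $O(1)$ of them. So we may assume that $\xi$ is supported in the unit ball, and then $|\xi|\le1$.

Now cut into cubes of diameter $\delta$. Those of mass below $\delta^{d+2}$ contribute $O(\delta^{d+1})$ to any translate of $\Theta_s$. Sort the others into $O(\log\delta^{-1})$ classes, within which the masses agree up to a factor of two. It suffices to treat one class. Take $\varepsilon_1$ from the projection theorem, with $\kappa\le\alpha$ small enough that Lemma 1 gives the hypothesis on the unit vector $\mathbf n\in L_s$.

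Suppose the class has mass at most $\delta^{\varepsilon_1/2}$. Apply Lemma 3 to its image under $v\mapsto(0,\delta^{-d/(d+1)}v)$. We may take $\beta_j=\varepsilon_1/2$ when $j_2<0$, and $\beta_j=\alpha$ when $j_2>0$. Then $\bar\beta=\frac{\alpha d}{d+1}+\frac{\varepsilon_1}{2(d+1)}$, which suffices.

Otherwise, the set $E$ of centres of its cubes satisfies the hypotheses of the projection theorem. Tile $L_s^\perp$ by cubes of diameter $\delta$. Call a tile heavy if the cubes whose centres project into it have total mass above $\delta^{\alpha d/(d+1)+\varepsilon_1/2}$. There are at most $\delta^{-\alpha d/(d+1)-\varepsilon_1/2}$ heavy tiles.

So, outside a set of $s$ of measure $\delta^{\varepsilon_1}$, the cubes above heavy tiles carry a proportion $O(\delta^{\varepsilon_1})$ of the class. Remove them. Each translate of $\Theta_s$ involves only $O(1)$ tiles, and the lemma follows. ∎

## 4. The walk has full dimension

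For small $r=(r_1,r_2)$, define the boxes
$$B(r)z=\{hz+v:\ h\in G,\ |h-1|\le r_1,\ |v|\le r_2\}.$$
In $G\ltimes V$ we have $B(r)^{-1}\subset B(2r)$ and $B(r)B(r)\subset B(3r)$. We use two further elementary facts.

- If $r'\le r$ coordinatewise, a box of size $r$ is covered by $O\big((r_1/r_1')^k(r_2/r_2')^{d+1}\big)$ boxes of size $r'$.
- The map $(h,v)\mapsto hz+v$ is injective for $|h-1|,|v|\le c\lambda(z)^{d+1}$.

Let $N$ be a large parameter. For $p\in(0,\infty)^2$ put $B_p=B(e^{-p_1N},e^{-p_2N})$. A quantity is *negligible* if it is $O(e^{-\eta N})$ for some fixed $\eta>0$. Call $(y,n)$ *$(C,N)$-admissible* if
$$C\big(N+\log H_{e^{CN}}(y)\big)\le n\le e^{N/C}.$$
This condition becomes stronger as $C$ grows. It implies that $(y,n-n')$ is $(C/2,N)$-admissible whenever $0\le n'\le CN/2$.

**Definition.** $D(p)$ is the supremum of the numbers $D'$ for which there are $C,\eta>0$ with the following property. For all $N\ge C$ and all $(C,N)$-admissible $(y,n)$, one can remove mass at most $e^{-\eta N}$ from the law of $y_n$ so that every box $B_pz$ has remaining mass at most $e^{-D'N}$.

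**Proposition 5.** $D(1,1)\ge k+d+1$.

The function $D$ is nonnegative and monotone. Rescaling $N$ shows that it is homogeneous of degree one. We may therefore assume that it is finite everywhere. The covering property gives
$$0\le D(p')-D(p)\le k(p_1'-p_1)+(d+1)(p_2'-p_2)\qquad(p\le p'). \tag{4.1}$$
So $D$ extends continuously to the closed quadrant. Applying (2.3) to balls in $X$ gives
$$D(p)\ge kp_1. \tag{4.2}$$

For fixed $\varepsilon,\beta>0$, large $C$, admissible $(y,n)$ and $Q=e^{\beta N}$, we have
$$\lambda(y_n)\ge e^{-\varepsilon N}\quad\text{and}\quad H_Q(y_n)\le Q^{2A_1}\quad\text{outside negligible probability.} \tag{4.3}$$
The first bound follows from (2.4). For the second, note that $y_n$ differs from $a_{\lfloor\tau_n\rfloor}u(s)y$ by a bounded element of $G$. Apply Lemma 2 at each integer time in $[\ell n/2,2\ell n]$ and use (2.2). The exceptional probability is $O(n/Q+e^{-cn})$, and $n\le e^{N/C}$.

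**Lemma 6.** $D(0,1)>0$.

*Proof.* We bound $D(p_1,1)$ below, independently of $p_1>0$. Fix small constants $\varepsilon\ll\beta$. Put $n'=\lfloor\beta N\rfloor$ and $Q=e^{A_2\beta N}$, where $A_2$ is large in terms of $d$ and $\ell$.

Condition on $z=y_{n-n'}$. By (4.3) we may assume $\lambda(z)\ge e^{-\varepsilon N}$ and $H_Q(z)\le Q^{2A_1}$. Write $\Lambda=\Lambda(z)$ and
$$S=\{M\in G:\ M\Lambda=\Lambda,\ |M|\le e^{5\ell\beta N},\ Mz=z+v\text{ for some }|v|\le e^{-N/2}\}.$$

*The elements of $S$ fix a common unit vector $v_*$.* Suppose not. Write $z=h_0(\mathbb Z^{d+1}+\zeta)$ with $|h_0^{\pm1}|\le e^{O(\varepsilon)N}$. The integer matrices $h_0^{-1}Mh_0-1$, for $M\in S$, have no common kernel. From their rows we form a nonsingular integer matrix $R$ with
$$|R|\le e^{O(\beta)N},\qquad \operatorname{dist}(R\zeta,\mathbb Z^{d+1})\le e^{O(\beta)N-N/2}.$$
Multiply by the adjugate of $R$. Then $b=|\det R|$ satisfies $b\le Q$ and $|bz|\le Qe^{-N/2}$. For small $\beta$ this contradicts $H_Q(z)\le Q^{2A_1}$.

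Let $g$ be the product of the last $n'$ steps, and put $\rho=e^{-c_1n'}$ with $c_1$ small. Call $g$ good if
$$|g^{\pm1}|\le e^{2\ell\beta N},\qquad |(gv_*)_{d+1}|\le\rho|gv_*|.$$
We always have $|(gv_*)_{d+1}|\le1$. By (2.1), (2.2) and Lemma 1, $g$ is good outside negligible probability.

Suppose $g,g'$ are good and $gz,g'z$ lie in the same box $B_{(p_1,1)}z_0$. Then $gz=hg'z+v$ with $|h-1|\le1/4$ and $|v|\ll e^{-N}$. Hence $g^{-1}hg'\in S$, so $gv_*=hg'v_*$. Fix $g'$ and put $v'=g'v_*/|g'v_*|$. Then
$$g\Lambda\in E:=\{hg'\Lambda:\ |h-1|\le1/4,\ |(hv')_{d+1}|\le2\rho\}.$$
The map $h\mapsto hv'$ is a submersion, uniformly in the unit vector $v'$. So $m_X(E^\rho)\ll\rho$. By (2.3), $\mathbb P(g\Lambda\in E)\ll\rho$ if $c_1$ and $\varepsilon/\beta$ are small. Averaging over $z$ gives $D(p_1,1)\ge c_1\beta$. ∎

The next lemma transfers Euclidean estimates to $D$.

**Lemma 7.** Fix $p\in(0,\infty)^2$, $0<\theta\le\min(p_1,p_2)/10$ and $D'\in\mathbb R$. Suppose there are $\varepsilon,\eta>0$ such that, for small $\delta$, every measure $\xi$ on $\mathfrak g\oplus V$ with $|\xi|\le1$ and
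$$\xi(z+U_j)\le\delta^{D(p+\theta j)/\theta-\varepsilon}\qquad\text{for all }z\text{ and }j\in[-1,1]^2 \tag{4.4}$$
is $(\delta^{D'/\theta},\delta^\eta)$-thin along $(T_s)$. Then $D(p)\ge D'$.

*Proof.* Put $\delta=e^{-\theta N}$, $r_i=e^{-p_iN}$ and $n'=\lfloor\theta N/\ell\rfloor$. Fix a small $\varepsilon'>0$, take $C$ large, and let $\nu$ be the law of $y_{n-n'}$.

Apply the definition of $D$ on a sufficiently fine finite grid of scales, and use (4.1) and (4.3). After removing negligible mass, $\nu$ is supported on $\{\lambda\ge e^{-\varepsilon'N}\}$ and
$$\nu(B_{p+\theta j}z)\le\delta^{D(p+\theta j)/\theta-\varepsilon/2}\qquad\text{for all }z\text{ and }j\in[-1,1]^2.$$

Using a maximal separated set of centres $z_i$, partition the support into cells with two properties. First, each box of size $\delta^{-2}r$ meets $O(1)$ cells. Second, the $i$-th cell lies in the image of $U_{(-2,-2)}$ under the chart
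$$\Phi_i(Z,v)=\exp(r_1Z)(z_i+r_2v).$$
For small $\varepsilon'$, the injectivity property holds on all boxes of size $O(\delta^{-2}r)$ about these points.

Two points of a chart satisfy $\Phi_i(Z',v')=h\Phi_i(Z,v)+v''$, where $h=\exp(r_1Z')\exp(-r_1Z)$ and $v''=r_2\exp(r_1Z')(v'-v)$. Since $r_1\le\delta^{10}$,
$$\big((h-1)/r_1,\ v''/r_2\big)=(Z'-Z,\ v'-v)+O(\delta^6). \tag{4.5}$$
Hence the pullback $\xi_i$ of the restriction of $\nu$ to the $i$-th cell satisfies (4.4). Apply the hypothesis to each $\xi_i$ and reassemble. This gives measures $\nu_s\le\nu$ with $\int|\nu-\nu_s|\,d\sigma\le\delta^\eta$.

A set $(a_{\theta N}u(s))^{-1}B_pz$ lies in a box of size $O(\delta^{-1}r)$, so it meets $O(1)$ cells. By injectivity, (4.5) and (3.1), its part in each cell pulls back into a translate of $O(1)T_s$. Thus its $\nu_s$-mass is $O(e^{-D'N})$.

Let $g$ be the product of the last $n'$ steps, and let $s$ be coded by these steps and an independent continuation. The pair $(g,s)$ is independent of $y_{n-n'}$. By (2.1) and (2.2), outside negligible probability,
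$$g=g_0\,a_{\theta N}u(s)\quad\text{with}\quad|g_0^{\pm1}|\le e^{\varepsilon'N}.$$
In that case the covering property gives $\nu_s(g^{-1}B_pz)\ll e^{-D'N+O(\varepsilon')N}$. Average $g_*\nu_s$ over these pairs, and let $\varepsilon'\to0$. ∎

*Proof of Proposition 5.* Lemmas 3 and 7 give
$$D(p)\ge\sum_j\pi(j)D(p+\theta j)\qquad\big(0<\theta\le\min(p_1,p_2)/10\big). \tag{4.6}$$
Put $\alpha=D(0,1)>0$ and $\Xi(p)=D(p)-kp_1-\alpha p_2$. By (4.1) and (4.2), $\Xi\le0$ and $\Xi$ vanishes on both axes.

We claim that $\Xi=0$. Otherwise let $-\beta<0$ be its minimum on the segment $p_1+p_2=1$, and let $p$ be the minimizer with the largest $p_1$. It is an interior point. The homogeneous function $\Xi+\beta(p_1+p_2)$ is nonnegative and vanishes at $p$. It satisfies (4.6), since $\pi$ has mean zero. So it vanishes at $p+\theta j$ for every $j\in\operatorname{supp}\pi$.

The linear form $p_2j_1-p_1j_2$ has $\pi$-mean zero and is nonzero when $j_1=0$. It is therefore positive for some $j\in\operatorname{supp}\pi$. Rescaling $p+\theta j$ then gives a minimizer with larger first coordinate, a contradiction. Thus
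$$D(p)=kp_1+\alpha p_2 .$$

Suppose $\alpha<d+1$, and let $\xi$ satisfy (4.4). Cut $\mathfrak g$ into cubes of diameter $\delta$. Restrict $\xi$ above one cube, project to $V$, and dilate by $\delta^{d/(d+1)}$. By (4.4) with $j_1=1$, the resulting measure gives each ball of radius $\rho\in[\delta,1]$ mass at most
$$\delta^{D(p)/\theta+k-\varepsilon-\alpha d/(d+1)}\rho^\alpha.$$
Normalize and apply Lemma 4. After removing an average proportion at most $\delta^{\varepsilon_0}$, each translate of $\Theta_s$ has mass at most $\delta^{D(p)/\theta+k-\varepsilon+\varepsilon_0}$.

The $\mathfrak g$-factor of $T_s$ has volume $\asymp1$ and all sides $\gg\delta$. So each of its translates meets $O(\delta^{-k})$ cubes. With $\varepsilon=\varepsilon_0/3$, it follows that $\xi$ is $(\delta^{D(p)/\theta+\varepsilon_0/2},\delta^{\varepsilon_0})$-thin along $(T_s)$. Lemma 7 gives $D(p)\ge D(p)+\theta\varepsilon_0/2$, which is absurd. Hence $\alpha\ge d+1$. ∎

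## 5. Equidistribution

For $m\in\{m_Y,m_1,m_2,\dots\}$ and real $f$ with $m(f)=0$, we have, uniformly in $m$,
$$\Big|\int f(gz)f(z)\,dm(z)\Big|\ll|g|^{-c}\|f\|^2\qquad(g\in G). \tag{5.1}$$
Indeed, these ergodic actions have a uniform spectral gap. For $d\ge2$ this is property (T). For $d=1$ it follows from Selberg's bound for congruence subgroups and from the temperedness of $L^2(Y)\ominus L^2(X)$, which has no $V$-invariant vectors [HT, Chapter V]. A spectral gap gives polynomial decay for Sobolev vectors [KM, §3]. Smoothing along $G$ then gives (5.1).

**Proposition 8.** There are $L,c>0$ such that the following hold.

1. If $Q\ge2$, $H_Q(y)\le Q^{2A_1}$ and $L\log Q\le t\le2L\log Q$, then $|\nu_{t,y}(f)-m_Y(f)|\ll Q^{-c}\|f\|$.
2. If $y\in Y_b$, $b\le e^{ct}$ and $\lambda(y)\ge e^{-ct}$, then $|\nu_{t,y}(f)-m_b(f)|\ll e^{-ct}\|f\|$.

*Proof.* Let $m$ be the relevant measure. Assume that $m(f)=0$, $\|f\|\le1$, and $t$ is large. For $o\in\mathrm{SO}(d)\subset G$, put $F_{o,t'}(z)=\nu_{t',z}(f\circ o)$. By (5.1) and Lemma 1,
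$$\int F_{o,t'}^2\,dm\ll\iint(1+e^{t'}|s-s'|)^{-c}\,d\sigma(s)\,d\sigma(s')\ll e^{-c't'}.$$
Let $\Phi$ be the supremum of $|F_{o,t'}|$ over all $o$ and all $t'\in[N/4,N/2]$. The function $F_{o,t'}(z)$ is $O(1)$-Lipschitz in $(o,t')$. Use a net of these parameters of mesh $e^{-c''N}$, with $c''$ small. This gives
$$m(\Phi)\ll e^{-2\eta_0N}$$
for some $\eta_0=\eta_0(\sigma)>0$. Also $\operatorname{Lip}\Phi\ll e^{N/2}$.

In case 1, take $C$ from the definition of $D(1,1)$ for the exponent $k+d+1-\eta_0$, and put $N=(\log Q)/C$. In case 2, put $N=t/L$. In both cases take $L$ large and $n=\lfloor(t-3N/8)/\ell\rfloor$. Then $n\asymp N$. By (2.1) and (2.2), $|\nu_{t,y}(f)|\le\mathbb E\,\Phi(y_n)$ up to a negligible error.

Let $B$ be the ball of radius $e^{-N}$ in $G\ltimes V$ (case 1) or in $G$ (case 2). Let $\operatorname{vol}$ be the Haar measure inducing $m$. After removing negligible mass, the law of $y_n$ becomes a measure $\nu$, supported on $\{\lambda\ge e^{-N/(2d+2)}\}$, with
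$$\nu(Bz)\ll e^{\eta_0N}\operatorname{vol}(B)\quad\text{for all }z.$$
In case 1 this is Proposition 5 together with (4.3), since $(y,n)$ is admissible. In case 2 it follows from (2.3), (2.4) and $\operatorname{vol}(B)\gg b^{-(d+1)}e^{-kN}$, if $c$ is small.

The ball $B$ injects at each point of the support of $\nu$. So averaging $\nu$ over $B$ gives a measure with density $O(e^{\eta_0N})$ with respect to $m$. Hence $\nu(\Phi)\ll e^{-N/2}+e^{\eta_0N}m(\Phi)$, which is negligible. ∎

*Proof of Theorem B.* Decreasing $Q$, we may assume $2L\log Q\le\varepsilon t/2$. We may also assume that $Q$ is large. Put $t_1=t-2L\log Q$ and $w=w(t_1)$.

Since $(1-\varepsilon/2)t_1\ge(1-\varepsilon)t$, Lemma 2 applies at time $t_1$. So $H_Q(g_wy)\le Q^{2A_1}$ outside probability $O(Q^{-1})$. By (2.1) and Proposition 8(1),
$$\mathbb E\,\Big|\mathbb E\big[f(a_tu(s)y)\mid w(t_1)\big]-m_Y(f)\Big|\ll Q^{-c}\|f\|. \tag{5.2}$$
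This implies the theorem. ∎

*Proof of Theorem C.* Take $\varepsilon_1>0$ much smaller than $\varepsilon$, and put $Q=e^{\varepsilon_1t}$. We find a probability measure $M$, depending only on $(\gamma,t,\varepsilon_1)$, and a time $t_1\ge(1-\varepsilon)t$, such that
$$\mathbb E\,\Big|\mathbb E\big[f(a_tu(s)y_\gamma)\mid w(t_1)\big]-M(f)\Big|\ll e^{-ct}\|f\|. \tag{5.3}$$

If $|by_\gamma|\ge e^{-(1-\varepsilon_1)t/(d+1)}$ for all $b\le Q$, then (5.2) gives (5.3) with $M=m_Y$.

Otherwise, since the points of $by_\gamma$ have integer last coordinate, we can write
$$y_\gamma=y'+v_0,\qquad y'\in Y_{b'},\quad b'\le Q,\quad v_0\in\mathbb R^d\times\{0\},\quad |v_0|\le e^{-(1-\varepsilon_1)t/(d+1)}.$$
The vector $v_0$ is fixed by $u(s)$. Therefore $a_tu(s)y_\gamma=a_tu(s)y'+v$, where $v=a_tv_0$ does not depend on $s$ and $|v|\le Q$. The function $f_v=f(\cdot+v)$ satisfies $\|f_v\|\ll Q\|f\|$.

Take $t_1=(1-\varepsilon)t$. By (2.4), $\lambda(g_{w(t_1)}y')\ge Q^{-1}$ outside probability $O(e^{-ct})$. Apply Proposition 8(2) for the remaining time $\varepsilon t-O(1)$. For small $\varepsilon_1$ it gives (5.3) with $M(f)=m_{b'}(f_v)$.

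Given $w(t_1)$, the function $h$ oscillates by $O(e^{-t_1}\operatorname{Lip}h)$. So (5.3) proves the theorem with $M(f)$ in place of the Lebesgue integral. Lebesgue measure on $[0,1]^d$ is itself self-similar. Choose $\varepsilon_1$ to work for both measures. Then the Lebesgue integral equals $M(f)+O(e^{-ct}\|f\|)$. ∎

## 6. Proof of Theorem A

Write $\mathbb E_\sigma$ and $\mathbb E_L$ for integration against $\sigma$ and against Lebesgue measure on $[0,1]^d$. Put
$$X_q(s)=\#\{p:|qs-p-\gamma|_\infty<\psi(q)\},\qquad \omega_q=\mathbb E_LX_q=(2\psi(q))^d.$$
A set used as a subscript, as in $X_I$ or $\omega_I$, denotes the sum over that set. Let
$$I_j=[2^j,2^{j+1})\cap\mathbb Z,\qquad \psi_j=\psi(2^j),\qquad W_j=2^j\psi_j^d.$$
Monotonicity gives $\sum_{2^j\le T}W_j\ll\Psi(T)$.

Fix $\varepsilon=\varepsilon(\sigma)\in(0,1/2)$, to be chosen in Lemma 10. Call $j$, and the integers in $I_j$, *small* if $W_j\le2^{\varepsilon j}$, and *large* otherwise.

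For an interval of integers $I$, the number $X_I(s)$ counts the points of $u(s)y_\gamma$ in
$$R_I=\{(x,z):\lfloor z\rfloor\in I,\ |x|_\infty<\psi(\lfloor z\rfloor)\},\qquad \operatorname{vol}R_I=\omega_I.$$
If $a_tR_I\subset B(0,r)$, then
$$\operatorname{vol}\{v:\operatorname{dist}(v,\partial(a_tR_I))\le\rho\}\ll\rho(r+\rho)^d. \tag{6.1}$$
Indeed, let $\phi$ be the non-increasing profile of $a_tR_I$. Away from the two end faces, this neighbourhood lies in $\{\phi(z+\rho)-\rho\le|x|_\infty\le\phi(z-\rho)+\rho\}$, and the integral over $z$ telescopes.

### 6.1. Large blocks

For a large $j$, take $t=\log(2^j/\psi_j)\ge j\log2-O(1)$. Then $a_tR_{I_j}$ lies in a ball of radius $O(W_j^{1/(d+1)})$.

By (2.4) and Borel–Cantelli, almost surely $\lambda(a_tu(s)\mathbb Z^{d+1})\ge j^{-2}$ for all but finitely many such $j$. The lattice then has a fundamental domain of diameter $O(j^{2d})$. By (6.1),
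$$X_I=\omega_I+O\big(j^{2d}W_j^{d/(d+1)}\big)\quad\text{for every interval }I\subset I_j.$$
A large $j$ with $2^j\le T$ satisfies $j\ll\log(2+\Psi(T))$. So if $\Psi(\infty)<\infty$, there are finitely many large blocks. Otherwise their total error up to $T$ is
$$O\big(\Psi(T)^{d/(d+1)}\log^{2d+1}\Psi(T)\big). \tag{6.2}$$

### 6.2. Small blocks under Lebesgue measure

Let $t_j=(1+1/d)\,j\log2$, so that $a_{t_j}(x,z)=(2^{j/d}x,2^{-j}z)$. Let $\chi_j(s)$ be the indicator of the event
$$\lambda(a_{t_j}u(s)\mathbb Z^{d+1})\ge2^{-4\varepsilon j}.$$
For small $q\in I_j$ and $d\ge2$, put $Z_q=X_q\chi_j$.

For $d=1$ we truncate further. Let $M_j=100(1+\sum_{i\le j}W_i)^2$. Let $\mathcal E_j$ be the set of $s$ for which some nonzero $(a,r)\in\mathbb Z^2$ satisfies
$$|r|\le2^j/M_j,\qquad |rs-a|\le\psi_j/M_j. \tag{6.3}$$
In this case put $Z_q=X_q\chi_j(1-\mathbf 1_{\mathcal E_j})$.

**Lemma 9.** With all indices restricted to small integers:

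(a) There are $\Delta(q',q)\ge0$ such that $\mathbb E_LZ_{q'}Z_q\le\omega_{q'}\omega_q+\Delta(q',q)$ for $q'\le q$, and
$$\sum_{q'\le q\le T}\Delta(q',q)\ll\Psi(T)\log(2+\Psi(T)).$$

(b) $\sum_q(\omega_q-\mathbb E_LZ_q)<\infty$.

*Proof.* Let $q'\le q$ and $g=\gcd(q,q')$. In one coordinate, the differences between the centres of the solution intervals form a progression of step $g/(qq')$. Each difference occurs $g$ times per period. The overlap length is a unimodal function of the difference, with integral $4\psi(q)\psi(q')/(qq')$ and maximum $2\psi(q)/q$. Comparing the sum with the integral gives
$$\mathbb E_LX_{q'}X_q\le\big(4\psi(q)\psi(q')+2g\psi(q)/q\big)^d. \tag{6.4}$$

**Part (a) for $d\ge2$.** Smallness gives $\psi(q')^{d-1}\ll q'^{-1/4}$. So we may take
$$\Delta(q',q)\ll\psi(q)^d\big(q'^{-1/4}g/q+(g/q)^2\big).$$
Its sum over $q'\le q$ is $O(\psi(q)^d\sum_{r\mid q}r^{-1})$. Summing over $q\in I_l$ gives $O(W_l)$.

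**Part (a) for $d=1$.** Let $q'\in I_j$, $q\in I_l$ and $L=4M_j2^{l-j}$.

If $g\le L$ or $g\ge2^j/L$, take $\Delta=2g\psi(q)/q$, as allowed by (6.4). For fixed $g$ there are $O(2^{j+l}/g^2)$ pairs, which contribute $O(2^{j-l}W_l/g)$. Since $g<2^{j+1}$, these values of $g$ contribute $O(2^{j-l}W_l\log L)$ in total.

If $L<g<2^j/L$, take $\Delta=\mathbb E_LZ_{q'}Z_q$. Write $q=gm$ and $q'=gm'$. For a pair of solutions put
$$x=qs-p-\gamma,\qquad x'=q's-p'-\gamma,\qquad h=m-m'>0,\qquad n=mp'-m'p.$$
Then $n+h\gamma=m'x-mx'$. So $(h,n)$ lies in the symmetric convex body
$$|h|\le2^{l+1}/g,\qquad |n+h\gamma|\le2^{l+2}\psi_j/g,$$
whose area is $O(2^lL/g^2)$.

Let $i=\gcd(h,n)$. Since $n=hp'+m'(p'-p)$ and $\gcd(h,m')=1$, the integer $i$ divides both $p-p'$ and $q-q'$. If $i\ge L$, then $(p-p',q-q')/i$ satisfies (6.3), so $Z_{q'}(s)=0$. Thus only pairs $(h,n)$ with $i<L$ contribute.

There are $O(L+2^lL/g^2)$ such pairs. Indeed, if the integer points of the body span the plane, their number is bounded by a constant times its area. Otherwise they are multiples of one primitive vector.

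For fixed $g$ there are $O(2^j/g)$ choices of $m'$. Given $(g,m',h,n)$, there are $g$ choices of $(p,p')$ modulo $\mathbb Z(q,q')$. Each contributes measure at most $2\psi_l/2^l$. The total is
$$\ll2^{j-l}\psi_l\sum_{L<g<2^j/L}\big(L+2^lL/g^2\big)\ll2^{j-l}W_l.$$
Summing both ranges of $g$ over $j\le l$ gives $O(W_l\log M_l)$. This proves (a).

**Part (b).** By (6.4) and the sums just computed, $\mathbb E_LX_{I_j}^2\ll(j+1)2^{2\varepsilon j}$. By (2.4) for Lebesgue measure, $\mathbb E_L(1-\chi_j)\ll2^{-4\varepsilon j}$ if $\varepsilon$ is small. Cauchy–Schwarz then shows that $\sum_j\mathbb E_LX_{I_j}(1-\chi_j)<\infty$.

It remains to treat $\mathcal E_j$ when $d=1$. In (6.3) we may take $r\ge1$ and $\gcd(a,r)=1$. If also $|qs-p-\gamma|<\psi_j$ with $q\in I_j$, then
$$|qa-pr-r\gamma|\le3W_j/M_j<1/2.$$
So the integer $qa-pr$ is determined by $r$. Given $(a,r)$, the number $q$ therefore lies in one residue class modulo $r$, and it determines $p$. This leaves at most $2^{j+1}/r$ pairs $(p,q)$, each contributing measure at most $2\psi_j/2^j$.

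Summing over $a$ modulo $r$ and over $r\le2^j/M_j$ gives $\mathbb E_LX_{I_j}\mathbf 1_{\mathcal E_j}\le4W_j/M_j$. This is summable by the definition of $M_j$. ∎

### 6.3. Transfer to $\sigma$

**Lemma 10.** If $\varepsilon$ is small enough, there is $c>0$ such that the following holds. For small $j\le l$ and intervals $I'\subset I_j$, $I\subset I_l$,
$$\mathbb E_\sigma Z_I=\mathbb E_LZ_I+O(2^{-cl}),\qquad \mathbb E_\sigma X_I\chi_l\le\omega_I+O(2^{-cl}), \tag{6.5}$$
$$\mathbb E_\sigma Z_{I'}Z_I\le\max\big(\mathbb E_LZ_{I'}Z_I,\ \omega_{I'}\omega_I\big)+O\big(2^{-cj}\omega_I+2^{-cl}\big). \tag{6.6}$$

*Proof.* We choose constants $\varepsilon\ll\beta\ll\zeta\ll1$, from right to left.

We have $Z_I(s)=F(a_{t_l}u(s)y_\gamma)$, where
$$F(y)=\#(y\cap R)\cdot\mathbf 1\big[\Lambda(y)\cap R'=\{0\}\big],\qquad R=a_{t_l}R_I.$$
Here $R'$ is the open ball of radius $2^{-4\varepsilon l}$. When $d=1$ we add to it the rectangle $|x|\le W_l/M_l$, $|z|\le1/M_l$. Both $R$ and $R'$ lie in a ball of radius $O(2^{\varepsilon l})$, and $\|F\|_\infty\ll2^{O(\varepsilon)l}$.

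Put $\rho=2^{-\beta l}$ and
$$F^+(y)=\sup_z\big(F(z)-\|F\|_\infty\rho^{-1}\operatorname{dist}(y,z)\big),\qquad F^-(y)=\inf_z\big(F(z)+\|F\|_\infty\rho^{-1}\operatorname{dist}(y,z)\big).$$
Then $0\le F^-\le F\le F^+\le\|F\|_\infty$ and $\|F^\pm\|\ll2^{2\beta l}$.

If $F^+(y)\ne F^-(y)$, then either a point of $y$ is within $O(2^{\varepsilon l}\rho)$ of $\partial R$, or a nonzero point of $\Lambda(y)$ is within that distance of $\partial R'$. For $y=a_{t_l}u(s)y_\gamma$ and $l$ beyond a constant, any such point has last coordinate $2^{-l}q$ with $q\ne0$.

For $q\neq0$, the point $qs$ is uniform modulo $\mathbb Z^d$ under Lebesgue measure. So the expected number of such points in a set $S$ is at most
$$\sum_q2^{-l}\operatorname{vol}_d\big(S\cap\{z=2^{-l}q\}\big).$$
This is at most the volume of the $2^{-l}$-neighbourhood of $S$. Use (6.1) and the analogous bound for $R'$. Writing $Z_I^\pm(s)=F^\pm(a_{t_l}u(s)y_\gamma)$, we obtain
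$$\mathbb E_L(Z_I^+-Z_I^-)\ll2^{-\beta l/2}. \tag{6.7}$$
Theorem C with $h=1$, applied to $F^\pm$, now gives the first part of (6.5). The same argument without the rectangle gives the second.

For (6.6), let $F'^+$ be the corresponding majorant for $I'$.

*If $l-j\le\zeta l$*, apply Theorem C with $h=1$ to $(F'^+\circ a_{t_j-t_l})\,F^+$. Its norm is $O(2^{(2\zeta+4\beta)l})$. So for small $\zeta$,
$$\mathbb E_\sigma Z_{I'}Z_I\le\mathbb E_LZ_{I'}^+Z_I^++O(2^{-cl})\le\mathbb E_LZ_{I'}Z_I+O(2^{-cl}).$$
The last step uses (6.7), the bounds on the suprema, and $j\ge l/2$.

*If $l-j>\zeta l$*, apply Theorem C with parameter $\zeta/2$, $f=F^+$ and $h=Z_{I'}^+$. Here $\operatorname{Lip}h\ll e^{(1-\zeta)t_l}2^{2\beta l}$. So for small $\beta$,
$$\mathbb E_\sigma Z_{I'}Z_I\le(\mathbb E_\sigma Z_{I'}^+)(\mathbb E_LZ_I^+)+O(2^{-cl})\le\big(\omega_{I'}+O(2^{-\beta j/2})\big)\big(\omega_I+O(2^{-\beta l/2})\big)+O(2^{-cl}).$$
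As $\omega_{I'}\ll2^{\varepsilon l}$, this gives (6.6). ∎

### 6.4. Conclusion

By (2.4) and Borel–Cantelli, $\sigma$-almost surely $\chi_j=1$ for all but finitely many $j$. By (6.5) and Lemma 9(b),
$$\sum_{j\text{ small}}\mathbb E_\sigma\big(X_{I_j}\chi_j-Z_{I_j}\big)<\infty.$$
Hence $\sum_{q\text{ small}}(X_q-Z_q)$ is almost surely finite.

If $\Psi(\infty)<\infty$, then (6.5) gives $\sum_j\mathbb E_\sigma Z_{I_j}<\infty$, and only finitely many blocks are large. This proves the convergence case.

Suppose $\Psi(\infty)=\infty$. For large $q$, set $Z_q=\omega_q$, and set $\Delta=0$ whenever one of its arguments is large. Let $I$ be any finite interval, and $I^*$ the set of its small elements. Summing Lemmas 9 and 10 over blocks gives
$$\mathbb E_\sigma Z_{I^*}\ge\omega_{I^*}-O(1),\qquad \mathbb E_\sigma Z_{I^*}^2\le\omega_{I^*}^2+2\sum_{q\in I}\sum_{q'\le q}\Delta(q',q)+O(1+\omega_I).$$
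Therefore
$$\mathbb E_\sigma(Z_I-\omega_I)^2\ll1+\omega_I+\sum_{q\in I}\sum_{q'\le q}\Delta(q',q). \tag{6.8}$$

We finish with the usual dyadic argument. Let $T_i$ be the least integer $T\ge0$ with $\Psi(T)\ge i$, so that $\Psi(T_i)=i+O(1)$. Let $S_n$ be the sum of $(Z_I-\omega_I)^2$ over all $I=(T_a,T_b]$ for which $(a,b]$ is a dyadic subinterval of $(0,2^n]$ with integer endpoints.

By (6.8) and Lemma 9(a), $\mathbb E_\sigma S_n\ll n^22^n$. So almost surely $S_n\le n^42^n$ for all but finitely many $n$. Each interval $(0,i]$ with $i\le2^n$ is a union of at most $n+1$ dyadic intervals. Cauchy–Schwarz gives
$$\sum_{q\le T}Z_q=\Psi(T)+O\big(\Psi(T)^{1/2}\log^{5/2}\Psi(T)\big)$$
for $T=T_i$. Since $Z_q\ge0$, the same holds for all large $T$.

Adding the error (6.2) from the large blocks proves the asymptotic formula. If $\psi(q)^d\le q^{-1+\varepsilon}$ for large $q$, there are only finitely many large blocks, which gives the sharper error. Theorem A is proved. ∎
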